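\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\def\calB{{\mathcal B}}\def\calP{{\mathcal P}}
\def\grJ{{\mathfrak J}}\def\grK{{\mathfrak K}}
\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\dbZ{{\mathbb Z}}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{{\,{\rm d}}}

\begin{document}
\title[A square and higher powers]{Sums of a square and higher powers:\\ the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that almost all natural numbers satisfying the necessary $2$-adic condition have the form $x^2+y_1^{k_1}+\dots+y_s^{k_s}$, provided only that $1/k_1+\dots+1/k_s>1/2$. This threshold is best possible. With two squares, every large integer is represented once the reciprocal sum exceeds $1$. In particular, two squares and $k+1$ positive $k$th powers suffice. The proofs use an iteration in which smooth Weyl sums are replaced by matrices of such sums.
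\end{abstract}
\maketitle

\section{Introduction}
A sum of positive integral powers is expected to take about as many values as counting and congruences allow. When the reciprocals of the exponents sum to $1$, there should be at least $X^{1-\eps}$ values up to $X$. When they sum to more than $1$, almost every integer passing the congruence tests should occur. The best known instance is that of three cubes, for which Wooley \cite{Woo2015} obtained $\gg X^{0.91709477}$ values by estimating fractional moments of smooth Weyl sums.

We do not settle the problem of three cubes, nor do we improve that exponent. We do confirm both expectations for every sum of powers in which one summand is a square, whatever the number and size of the other exponents.

Throughout, $k_1,\dots,k_s$ are fixed integers, each at least $2$, and
$$\sigma=1/k_1+\dots+1/k_s.$$
We consider the solubility in natural numbers of the equation
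\begin{equation}\label{1.1}
N=x^2+y_1^{k_1}+\dots+y_s^{k_s}.
\end{equation}

\begin{theorem}\label{t1}
Suppose that $\sigma>\frac12$. Then \eqref{1.1} is soluble in natural numbers for all but $o(X)$ of those natural numbers $N\le X$ for which it is soluble in $\dbZ_2$.
\end{theorem}

The $2$-adic condition holds for all $N$ if some $k_i$ is odd, since every $2$-adic unit is then a $k_i$th power. It also holds if $s\ge7$, since one can then arrange that $N-\sum y_i^{k_i}\equiv1\pmod 8$. In the other direction, the number of solutions of \eqref{1.1} with $N\le X$ is at most the volume
$$\frac{\Gamma(3/2)\prod_i\Gamma(1+1/k_i)}{\Gamma(3/2+\sigma)}X^{1/2+\sigma}.$$
This is less than $0.9X$ when $\sigma\le\frac12$ and $X$ is large. Thus the threshold is sharp, and for equal exponents we obtain the exact number of summands.

\begin{corollary}\label{c2}
Suppose that $k\ge3$ is odd, or that $k\ge12$. The least $s$ for which almost all natural numbers are the sum of a square and $s$ positive $k$th powers is $\lfloor k/2\rfloor+1$.
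\end{corollary}

The cases $(k_1,k_2)=(3,3)$, $(3,4)$ and $(3,5)$ of Theorem \ref{t1} are due respectively to Davenport and Heilbronn \cite{DH}, Roth \cite{Roth} and Vaughan \cite{Vau1980}. At and below the threshold we obtain the expected exponent.

\begin{theorem}\label{t3}
Suppose that $\sigma\le\frac12$ and $\eps>0$. Then \eqref{1.1} is soluble in natural numbers for $\gg X^{1/2+\sigma-\eps}$ integers $N\le X$.
\end{theorem}

A second square allows us to represent all large integers, with no congruence condition.

\begin{theorem}\label{t4}
Suppose that $\sigma>1$. Then for every sufficiently large $N$, the equation
\begin{equation}\label{1.2}
N=x_1^2+x_2^2+y_1^{k_1}+\dots+y_s^{k_s}
\end{equation}
is soluble in natural numbers. In particular, every large integer is the sum of two squares and $k+1$ positive $k$th powers.
\end{theorem}

Here the hypothesis says that the reciprocals of all the exponents sum to more than $2$. This is the whole range that square-root cancellation on the minor arcs would deliver. For earlier work on squares and higher powers, see Br\"udern \cite{Bru} and Br\"udern and Wooley \cite{BWsq}.

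These theorems rest on a moment estimate. Fix natural numbers $k\ge2$ and $n$, let $M$ be large, and let $\calP_1,\dots,\calP_n$ be disjoint sets of primes in $(M/2,M]$. Put $\calB_0=\{1\}$ and
$$\calB_j=\{m_1\cdots m_j:m_i\in\calP_i\}\quad(1\le j\le n).$$
For real $p\ge k$, write
\begin{equation}\label{1.3}
\gamma=\frac{2(k-1)}{p+k-2}\quad\text{and}\quad
\lambda=\frac{p(p-2)+k}{p+k-2}=p-k+\tfrac12k\gamma .
\end{equation}

\begin{theorem}\label{t5}
Suppose that $p\ge k$, $0\le j\le n$ and $|c_x|\le1$. Then
$$\int_0^1\Bigl|\sum_{x\in\calB_j}c_xe(\alpha x^k)\Bigr|^p\d\alpha
\ll_{k,p,n}M^{\lambda j+kp}.$$
\end{theorem}

What our applications need is that the excess $\Delta=\frac12k\gamma$ falls below $k/2$ as soon as $p>k$. For comparison, the iterative method of Vaughan \cite{Vau1989} and Wooley \cite{Woo1992} supplies, for even $p$, the excess given by $\Delta e^{\Delta/k}=ke^{1-p/k}$ (see \cite{Woo1993}). This falls below $k/2$ only when $p>(\frac12+\log2)k$, about $1.193k$. The recent estimates of Chow and Dietmann \cite{CD} and Davidson \cite{Dav}, which give $G(k)\ll k$, concern higher moments.

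In the classical iteration, one extracts a prime $m$ from all but two of the variables, so that the remaining two have congruent $k$th powers modulo $m^k$. The Weyl sum is thereby replaced by a vector indexed by residue classes. For a sum with $P$ terms of modulus one, no amount of refinement brings the mean square norm of this vector below $P$. In \S2 we assign the new moduli alternately to the rows and the columns of a matrix. At the end of this process the operator norm is bounded. The use of both rows and columns is familiar from the noncommutative Khintchine inequality \cite{LP} and from noncommutative $\Lambda(p)$ sets \cite{Har}, and the splitting in \eqref{2.3} is in the spirit of Cotlar's almost orthogonality lemma.

In \S3 we restrict Theorem \ref{t5} to major arcs of given height, adapting the rescaling argument of Br\"udern and Wooley \cite{BW2023}. The square is brought in during \S4, where we prove Theorem \ref{t3}. Theorems \ref{t1} and \ref{t4} are established in \S5.

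We write $e(z)=e^{2\pi iz}$. A statement involving $\eps$ is asserted for every $\eps>0$. Implicit constants may depend on $\eps$, on the exponents, and on the fixed parameters $p,n,\delta,\kappa$, but never on the coefficients $c_x$.

\section{A mean value estimate for matrices}
We first recall some facts about Schatten norms (see \cite[Chapter 2]{Sim}). For a matrix $A$ and $p\ge1$, let $|A|_p$ be the $\ell^p$ norm of the sequence of its singular values. This is a norm, unchanged by transposition and by permutation of rows or columns. One has $|\tr AB|\le|A|_p|B|_{p'}$ when $1/p+1/p'=1$. Moreover, if $A$ is positive semidefinite and $0<\tau\le1$, then
\begin{equation}\label{2.1}
|AB|_u\le|A^{1/\tau}B|_2^{\tau}\,|B|_p^{1-\tau},\quad\text{where}\quad
\frac1u=\frac\tau2+\frac{1-\tau}p .
\end{equation}
For definite $A$, this is the three lines theorem for Schatten norms applied to $z\mapsto A^{z/\tau}B$, the imaginary powers of $A$ being unitary. The general case follows by continuity. When $F$ is a continuous matrix-valued function of period $1$, we put
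$$\|F\|_p=\Bigl(\int_0^1|F(\alpha)|_p^p\d\alpha\Bigr)^{1/p}.$$

Let $q$ and $r$ be coprime squarefree numbers composed of primes from $(M/2,M]$. Writing $\omega$ for the number of prime factors, suppose that
$$\omega(q)+\omega(r)=l\quad\text{and}\quad|\omega(q)-\omega(r)|\le1.$$
Let $c_x$ $(x\in\calB_j)$ satisfy $|c_x|\le1$, with $c_x=0$ unless $(x,qr)=1$. Form the matrix $F(\alpha)$, with rows indexed by $a\in\dbZ/q^k\dbZ$ and columns by $b\in\dbZ/r^k\dbZ$, whose entries are
$$F_{a,b}(\alpha)=\sum_{\substack{x\in\calB_j\\ x^k\equiv a\ ({\rm mod}\ q^k)\\ x^k\equiv b\ ({\rm mod}\ r^k)}}c_xe(\alpha x^k).$$
We say that $F$ has \emph{type} $(j,l)$, and denote by $K(j,l)$ the supremum of $\|F\|_p$ over all $F$ of this type. The sums in Theorem \ref{t5} are the matrices of type $(j,0)$.

\begin{lemma}\label{l21}
When $p\ge2$ and $kl\ge2j+k$, one has $K(j,l)^p\ll_l M^j$.
\end{lemma}

\begin{proof}
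Both $\omega(q)$ and $\omega(r)$ are at least $(l-1)/2\ge j/k$, so that $q^k\gg M^j$ and $r^k\gg M^j$. The primes dividing $q$ exceed $k$. By Hensel's lemma, a reduced residue modulo $q^k$ therefore has at most $k^{\omega(q)}$ roots of order $k$. Since $\calB_j\subseteq[1,M^j]$, only $O(1)$ values of $x$ contribute to any one row of $F$. The same holds for columns. By Schur's test, all singular values of $F(\alpha)$ are $O(1)$, and hence $|F(\alpha)|_p^p\ll|F(\alpha)|_2^2\ll M^j$.
\end{proof}

The next lemma supplies the iterative step.

\begin{lemma}\label{l22}
Suppose that $p\ge4$ and $1\le j\le n$. Then
\begin{equation}\label{2.2}
K(j,l)^p\ll M^{p/2}K(j-1,l)^p+M^{p-2}K(j-1,l)^{p-2}K(j,l+1)^2.
\end{equation}
\end{lemma}

\begin{proof}
Abbreviate $K(j,l)$, $K(j-1,l)$ and $K(j,l+1)$ to $K$, $K_-$ and $K_+$. Let $F$ have type $(j,l)$. After transposing if necessary, we may suppose that $\omega(r)\le\omega(q)$.

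For $m\in\calP_j$ with $m\nmid qr$, let $G_m$ be the part of $F$ arising from the terms with $m\mid x$, and put $H_m=F-G_m$. Each $x\in\calB_j$ has exactly one prime factor in $\calP_j$. Thus $F=\sum_mG_m$, and
\begin{equation}\label{2.3}
F^*F=\sum_mG_m^*G_m+\sum_mG_m^*H_m.
\end{equation}
Up to a permutation of rows and columns, $G_m(\alpha)$ is a matrix of type $(j-1,l)$ evaluated at $m^k\alpha$. Hence $G_m$ has period $m^{-k}$, and $\|G_m\|_p\le K_-$. Also $H_m$ has type $(j,l)$, so that $\|H_m\|_p\le K$.

Fix $m$, and put $A=(G_mG_m^*)^{1/2}$ and $\tau=2/(p-2)$. The matrices $G_m^*H_m$ and $AH_m$ have the same singular values, and $\tau/2+(1-\tau)/p=2/p$. By \eqref{2.1} and H\"older's inequality in $\alpha$, we obtain
\begin{equation}\label{2.4}
\|G_m^*H_m\|_{p/2}\le I^{\tau/2}K^{1-\tau},\quad\text{where}\quad
I=\int_0^1\tr\bigl(A^{p-2}H_mH_m^*\bigr)\d\alpha .
\end{equation}

The $(a,a')$ entry of $H_mH_m^*$ is the sum of $c_x\overline{c_y}e(\alpha(x^k-y^k))$ over those $x,y\in\calB_j$, coprime to $m$, with
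$$x^k\equiv a\ ({\rm mod}\ q^k),\quad y^k\equiv a'\ ({\rm mod}\ q^k),\quad
x^k\equiv y^k\ ({\rm mod}\ r^k).$$
Since $A$ has period $m^{-k}$, the value of $I$ is unchanged when $H_mH_m^*$ is averaged over the shifts $\alpha\mapsto\alpha+i/m^k$ $(0\le i<m^k)$. This averaging strengthens the last congruence to one modulo $(rm)^k$. The average is therefore $\widetilde H\widetilde H^*$, where $\widetilde H$ is formed with the coefficients of $H_m$ and the pair $(q,rm)$. This matrix has type $(j,l+1)$. H\"older's inequality, for traces and then for integrals, now gives
$$I\le\|A\|_p^{p-2}\|\widetilde H\|_p^2\le K_-^{p-2}K_+^2.$$

We insert this bound into \eqref{2.4}, and apply the triangle inequality to \eqref{2.3}. Since $\|F\|_p^2=\|F^*F\|_{p/2}$, taking the supremum over $F$ yields
$$K^2\le MK_-^2+MK_-K_+^{\tau}K^{1-\tau}.$$
Either $K^2\le2MK_-^2$, or else $K^{1+\tau}\le2MK_-K_+^\tau$. As $(1+\tau)(p-2)=p$, each alternative implies \eqref{2.2}.
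\end{proof}

\begin{proof}[The proof of Theorem \ref{t5}]
It follows from \eqref{1.3} that
\begin{equation}\label{2.5}
\lambda-\frac p2=\frac{(p-2)(p-k)}{2(p+k-2)}\ge0
\quad\text{and}\quad (p-2)\lambda+k(\lambda-1)=p(p-2).
\end{equation}
By orthogonality and Hua's lemma \cite[Lemma 2.5]{Vau1997}, the fourth moment of the sum in question is $O(M^{2j+\eps})$. H\"older's inequality thus settles the case $p\le4$, and we may suppose that $p>4$.

Put $h=2j+2k-kl$ and $\phi=j+\frac12(\lambda-1)h$. We show by induction on $h$ that
\begin{equation}\label{2.6}
K(j,l)^p\ll M^{\phi}\quad(0\le j\le n,\ l\ge0,\ h\ge0).
\end{equation}
Only boundedly many pairs $(j,l)$ are involved. When $h\le k$, the bound follows from Lemma \ref{l21}, and when $j=0$ one has $K(j,l)\le1$.

In the remaining cases, the inductive hypothesis applies to $(j-1,l)$ and $(j,l+1)$, with respective exponents $\phi-\lambda$ and $\phi-\frac12k(\lambda-1)$. The two terms on the right of \eqref{2.2} are then bounded by powers of $M$ with exponents
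$$\phi+\frac p2-\lambda\quad\text{and}\quad
\phi+p-2-\frac{(p-2)\lambda+k(\lambda-1)}p .$$
By \eqref{2.5}, neither exceeds $\phi$, and \eqref{2.6} follows. When $l=0$ we have $\phi=\lambda j+k(\lambda-1)\le\lambda j+kp$, as required.
\end{proof}

\section{Mean values restricted to major arcs}
In this section $p\ge k$ is fixed and $\gamma$ is given by \eqref{1.3}. Note that $0<\gamma\le1$, and that
\begin{equation}\label{3.1}
1+(1-p)/k\le\gamma .
\end{equation}
Indeed, the left side is not positive when $p\ge k+1$. For smaller $p$ it is at most $\frac12$, whereas $\gamma\ge\frac23$. For a continuous function $g$ of period $1$, define
$$J(g;Y,Q)=\sum_{q\le Q}\sum_{\substack{a=1\\(a,q)=1}}^q\int_{|t|\le Q/q}|g(a/q+t/Y)|^p\d t.$$

\begin{lemma}\label{l31}
Let $g(\alpha)=W^{-1}\sum_wg_w(w^k\alpha)$, where $w$ runs over a set of natural numbers with $W\ll w\le W$. Suppose that $\Lambda,\Xi\ge0$, and that
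$$J(g_w;Y,Q)\le\Lambda(Q^\gamma+\Xi Q^2)$$
for all $w$ and all $Q\ge1$. Then for $Q\ge1$ one has
$$J(g;YW^k,Q)\ll(QW)^\eps\Lambda(Q^\gamma+\Xi Q^2).$$
\end{lemma}

\begin{proof}
For $q\le Q$ one has $\sum_{w\le W}(q,w)\ll WQ^\eps$. H\"older's inequality therefore gives
$$|g(\alpha)|^p\ll Q^\eps W^{-1}\sum_w(q,w)^{1-p}|g_w(w^k\alpha)|^p.$$
Fix $w$ and a divisor $d\le Q$ of $w^k$, and consider those $q$ with $(q,w^k)=d$. For these, $(q,w)\ge d^{1/k}$. The fraction $aw^k/q$ has reduced denominator $q/d$, and each fraction modulo $1$ arises from at most $d$ values of $a$.

Substitute $t'=(w/W)^kt$, so that $|t'|\le(Q/d)/(q/d)$. By \eqref{3.1}, the contribution of these $q$, apart from the factor $Q^\eps W^{-1}$, is
$$\ll d^{1+(1-p)/k}J(g_w;Y,Q/d)\le\Lambda(Q^\gamma+\Xi Q^2).$$
It remains to sum over the $O(W^\eps)$ divisors $d$, and then over $w$.
\end{proof}

\begin{lemma}\label{l32}
Let $g(\alpha)=M^{-j}\sum_{x\in\calB_j}c_xe(\alpha x^k)$ with $|c_x|\le1$, and put $Y=M^{kj}$. Then for $Q\ge1$ one has
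$$J(g;Y,Q)\ll M^{k(p+1)+\eps}\bigl(Q^\gamma+Q^2Y^{\gamma/2-1}\bigr).$$
\end{lemma}

\begin{proof}
For given $\alpha$, there are $O(1+Q^2/Y)$ coprime pairs $(q,a)$ with $1\le q\le Q$ and $|q\alpha-a|\le Q/Y$. To see this, note that they are primitive lattice points in a parallelogram of area $4Q^2/Y$ centred at the origin. If there are two of them, then they are linearly independent, and the number of lattice points is bounded by a constant multiple of the area. Theorem \ref{t5} consequently yields
$$J(g;Y,Q)\ll(Y+Q^2)\int_0^1|g(\alpha)|^p\d\alpha\ll M^{kp}(Y+Q^2)Y^{\gamma/2-1}.$$
This suffices when $Y\le M^kQ^2$, and in particular when $j=0$.

When $Y>M^kQ^2$ we use induction on $j$. Write
$$g(\alpha)=M^{-1}\sum_{m\in\calP_j}g_m(m^k\alpha),$$
where each $g_m$ is a sum of the same shape over $\calB_{j-1}$. Apply Lemma \ref{l31} with $W=M$ and $\Xi=(Y/M^k)^{\gamma/2-1}$. Since now $\Xi Q^2\le Q^\gamma$ and $Q\le M^{kn}$, the desired bound follows.
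\end{proof}

We next define the generating function for a $k$th power. As in \cite{Dav}, we attach a short unrestricted factor to the product of primes, in order to simplify the major arcs. Fix $\delta,\kappa\in(0,1)$, let $X$ be large, and put
$$P=X^{1/k}\quad\text{and}\quad M=P^{(1-\delta)/n}.$$
Share the primes of $(M/2,M]$ as evenly as possible among $\calP_1,\dots,\calP_n$, so that $|\calB_n|\gg(M/\log M)^n$. Define
\begin{equation}\label{3.2}
f_k(\alpha)=\frac1{|\calB_n|}\sum_{x\in\calB_n}\frac xP\sum_{\kappa P/x<z\le P/x}e\bigl(\alpha(xz)^k\bigr).
\end{equation}
This is a sum over positive $k$th powers not exceeding $X$, with non-negative weights, and $f_k(0)\asymp1$.

\begin{lemma}\label{l33}
When $1\le Q\le2X^{1/2}$, one has
$$J(f_k;X,Q)\ll X^{(p+2)/n}Q^{\gamma+2\delta}.$$
\end{lemma}

\begin{proof}
Put $W=2^nP^\delta$ and $Y=M^{kn}=X^{1-\delta}$. In \eqref{3.2} we have $W\ll z\le W$ and $x/P\ll W^{-1}$. Thus, apart from a scalar factor $O(X^\eps)$, the function $f_k$ has the form $W^{-1}\sum_zg_z(z^k\alpha)$, with each $g_z$ as in Lemma \ref{l32} for $j=n$. Since $YW^k=2^{nk}X$, Lemmata \ref{l31} and \ref{l32} give
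$$J(f_k;X,Q)\le J(f_k;YW^k,2^{nk}Q)\ll X^{(p+1)/n+\eps}\bigl(Q^\gamma+Q^2Y^{\gamma/2-1}\bigr).$$
Finally, $Y\gg Q^{2-2\delta}$, whence $Q^2Y^{\gamma/2-1}\ll Q^{\gamma+2\delta}$.
\end{proof}

\section{Pruning with a square}
Define the height of a real number $\alpha$ by
$$H(\alpha)=\min_{q\ge1,\ a\in\dbZ}\max\{q,X|q\alpha-a|\}.$$
The minimum is attained at a coprime pair, and $H(\alpha)\le X^{1/2}$ by Dirichlet's theorem. Let $\grM(Q)$ be the set of $\alpha\in[0,1)$ with $H(\alpha)\le Q$. Its measure is $O(Q^2/X)$. For $p\ge k$ and $1\le Q\le2X^{1/2}$, Lemma \ref{l33} shows that
\begin{equation}\label{4.1}
\int_{\grM(Q)}|f_k(\alpha)|^p\d\alpha\ll X^{-1+(p+2)/n}Q^{\gamma+2\delta}.
\end{equation}

Write
$$\theta(\alpha)=X^{-1/2}\sum_{\kappa\sqrt X<x\le\sqrt X}e(\alpha x^2),$$
$$S_k(q,a)=\sum_{x=1}^qe(ax^k/q)\quad\text{and}\quad v_k(t)=\int_\kappa^1e(tu^k)\d u.$$
One has $v_k(t)\ll(1+|t|)^{-1}$. Also, by \cite[Theorem 4.2]{Vau1997},
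\begin{equation}\label{4.2}
q^{-1}S_k(q,a)\ll q^{-1/k}\quad\text{when }(a,q)=1.
\end{equation}

\begin{lemma}\label{l41}
One has $\theta(\alpha)\ll H(\alpha)^{\eps-1/2}$ for all $\alpha$. When $H(\alpha)\le X^{\delta/(2k)}$, one has also $f_k(\alpha)\ll H(\alpha)^{\eps-1/k}$.
\end{lemma}

\begin{proof}
Let $H=H(\alpha)$ be attained at $(q,a)$, and write $\alpha=a/q+t/X$, so that $H\asymp q(1+|t|)$. By \cite[Theorem 4.1]{Vau1997},
\begin{equation}\label{4.3}
\theta(\alpha)=q^{-1}S_2(q,a)v_2(t)+O\bigl(X^{-1/2}q^{1/2+\eps}(1+|t|)^{1/2}\bigr).
\end{equation}
The first assertion follows, because $H\le X^{1/2}$.

Next split the inner sum of \eqref{3.2} into residue classes modulo $q$, and apply partial summation. Since $x/P\le X^{-\delta/k}$, we obtain
\begin{equation}\label{4.4}
f_k(\alpha)=\frac{v_k(t)}{|\calB_n|}\sum_{x\in\calB_n}q^{-1}S_k(q,ax^k)+O\bigl(q(1+|t|)X^{-\delta/k}\bigr).
\end{equation}
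Under our hypothesis the error is $O(H^{-1})$. By \eqref{4.2}, each summand is $O((q,x)q^{-1/k})$. The mean of $(q,x)$ over $\calB_n$ is $1$ when $q\le M/2$. For larger $q$ it is
$$\ll(\log M)^nM^{-n}\sum_{x\le M^n}(q,x)\ll q^\eps .$$
This gives the second assertion.
\end{proof}

\begin{lemma}\label{l42}
Let $l_1,\dots,l_u$ be integers, each at least $2$, and suppose that $\rho=\sum_i1/l_i$ exceeds $1$. Then $\delta$, $n$ and $\nu>0$ may be chosen so that, uniformly for $Q\ge1$,
$$\int_{[0,1)\setminus\grM(Q)}|\theta(\alpha)^2f_{l_1}(\alpha)\cdots f_{l_u}(\alpha)|\d\alpha\ll X^{-1}Q^{-\nu}.$$
\end{lemma}

\begin{proof}
Put $p_i=\rho l_i$, so that $\sum_i1/p_i=1$ and $p_i>l_i$. Let $\gamma_i<1$ be the exponent \eqref{1.3} associated with $(k,p)=(l_i,p_i)$. Write
$$\ell=\max_il_i,\quad\eta=\min\{\rho-1,1-\gamma_1,\dots,1-\gamma_u\},\quad\delta=\eta/8,$$
and take $n$ so large that $2\ell(\rho\ell+2)/(\delta n)\le\eta/4$.

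For $1\le T<X^{1/2}$, let $I(T)$ be the integral of the same integrand over $\grM(2T)\setminus\grM(T)$. When $2T\le X^{\delta/(2\ell)}$, Lemma \ref{l41} gives
$$I(T)\ll(T^2/X)T^{\eps-1-\rho}\ll X^{-1}T^{\eps-\eta}.$$
For larger $T$, our choice of $n$ ensures that $X^{(p_i+2)/n}\ll T^{\eta/4}$. We bound $\theta$ by Lemma \ref{l41}, and then apply H\"older's inequality and \eqref{4.1}. This yields
$$I(T)\ll T^{\eps-1}X^{-1}T^{\eta/4}T^{1-\eta+2\delta}=X^{-1}T^{\eps-\eta/2}.$$
Summing over $T=2^iQ$ $(i\ge0)$ proves the lemma with $\nu=\eta/4$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t3}]
Take $\kappa=\frac12$, and put $\Phi=\theta f_{k_1}\cdots f_{k_s}$ and $\ell=\max_ik_i$. We use \eqref{4.1} with $p=k=k_i$, in which case $\gamma=1$. Since $2\sigma\le1$, H\"older's inequality shows that
$$\int_{\grM(T)}|f_{k_1}\cdots f_{k_s}|^2\d\alpha\ll X^{-1+(\ell+2)/n}T^{2(1-2\sigma)+2\sigma(1+2\delta)}.$$
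A dyadic dissection by height, together with Lemma \ref{l41}, now gives
$$\int_0^1|\Phi(\alpha)|^2\d\alpha\ll X^{-1/2-\sigma+\delta+(\ell+3)/n}.$$
The Fourier coefficients of $\Phi$ sum to $\Phi(0)\gg1$. They are supported on integers $N\le(s+1)X$ of the form \eqref{1.1}. The theorem follows from Cauchy's inequality, on taking $\delta$ small and $n$ large.
\end{proof}

\section{The representation theorems}
We treat Theorems \ref{t1} and \ref{t4} together. Put $b=1$ for the former and $b=2$ for the latter. Let $r=s+b$, noting that $r\ge3$, and denote all $r$ exponents in \eqref{1.1} or \eqref{1.2} by $e_1,\dots,e_r$. Take $\kappa=1/r$, and define
$$\Phi=\theta^bf_{k_1}\cdots f_{k_s}\quad\text{and}\quad
R(N)=X\int_0^1\Phi(\alpha)e(-N\alpha)\d\alpha .$$
Then $N$ has the desired representation whenever $R(N)\ne0$. We choose $\delta$, $n$ and $\nu$ by Lemma \ref{l42}. For $b=2$ that lemma is applied to $k_1,\dots,k_s$, and for $b=1$ to the list in which each $k_i$ is repeated twice.

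Let $Q$ be a large fixed integer, and put $L=Q!$. Let $\grK$ be the set of points $a/L+t/X$ modulo $1$, with $1\le a\le L$ and $|t|\le Q$. Then $\grM(Q)\subseteq\grK$. For large $X$, the arcs comprising $\grK$ are disjoint, and the integers $x$ in \eqref{4.4} are coprime to $L$, so that $S_k(q,ax^k)=S_k(q,a)$ for $q\mid L$. Hence \eqref{4.3} and \eqref{4.4} give
\begin{equation}\label{5.1}
R(N)=\grS_L(N)\grJ_Q(N/X)+E(N)+o(1)\quad(X\to\infty),
\end{equation}
uniformly in $N$, where
$$\grS_L(N)=\sum_{q\mid L}\sum_{\substack{a=1\\(a,q)=1}}^qe(-aN/q)\prod_{i=1}^rq^{-1}S_{e_i}(q,a),$$
$$\grJ_Q(\xi)=\int_{-Q}^Qe(-\xi t)\prod_{i=1}^rv_{e_i}(t)\d t,\qquad
E(N)=X\int_{[0,1)\setminus\grK}\Phi(\alpha)e(-N\alpha)\d\alpha .$$

As $Q\to\infty$, the function $\grJ_Q$ converges uniformly to the density of $u_1^{e_1}+\dots+u_r^{e_r}$ on $[\kappa,1]^r$. This density is continuous, and is positive on $(\sum_i\kappa^{e_i},r)$. Since $\sum_i\kappa^{e_i}\le1/r<\frac12$, we have $\grJ_Q(\xi)\gg1$ for $\frac12\le\xi\le1$, uniformly for large $Q$.

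By orthogonality, $L^{r-1}\grS_L(N)$ counts the solutions of the relevant equation modulo $L$. In particular, $\grS_L(N)$ is non-negative and multiplicative in $L$.

\begin{lemma}\label{l51}
Let $\varpi$ be a prime and $h\ge1$. Suppose that the equation has a solution in $\dbZ_\varpi$ in which some variable is not divisible by $\varpi^h$. Then $\grS_{\varpi^l}(N)\gg_{\varpi,h}1$, uniformly in $l$ and $N$. The hypothesis holds with $h=1$, for every $N$, if $\varpi$ is odd or if $b=2$.
\end{lemma}

\begin{proof}
At the given solution, the partial derivative with respect to the distinguished variable has valuation at most $w=(h+1)\max_ie_i$. By Hensel's lemma, every choice of the other variables agreeing with this solution modulo $\varpi^{2w+1}$ extends to a solution. Thus $\grS_{\varpi^l}(N)\ge\varpi^{-(2w+1)(r-1)}$ for all $l$.

Suppose that $\varpi$ is odd. Modulo $\varpi$ there are $(\varpi-1)/2$ non-zero squares, and at least $1+(\varpi-1)/k_i$ residues of $k_i$th powers. Since $(\frac12+\sigma)(\varpi-1)>\varpi-1$, the Cauchy--Davenport theorem provides a solution modulo $\varpi$ in which the first square is non-zero. This lifts to $\dbZ_\varpi$.

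Finally, if $b=2$ then $s\ge3$, and we may choose $y_i\in\{0,1\}$ so that $N-\sum y_i^{k_i}\equiv1\pmod4$. Such a number has the form $x_1^2$ or $x_1^2+2^2$, with $x_1$ a unit of $\dbZ_2$.
\end{proof}

Given a large number $z$, write $L=L_0L_1$, where $L_0$ is composed of the primes not exceeding $z$, and $L_1$ of the remaining primes.

\begin{proof}[The proof of Theorem \ref{t4}]
Take $X=N$. By \eqref{4.2},
$$\grS_{L_1}(N)-1\ll\sum_{q>z}q^{-\sigma}\ll z^{1-\sigma}.$$
Fix $z$ so that $\grS_{L_1}(N)\ge\frac12$. Lemma \ref{l51} then shows that $\grS_L(N)\gg1$, uniformly in $N$ and $Q$. Moreover, Lemma \ref{l42} gives $E(N)\ll Q^{-\nu}$. On fixing $Q$ sufficiently large, we conclude from \eqref{5.1} that $R(N)\gg1$ for all large $N$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Consider the integers $N\in(X/2,X]$ for which \eqref{1.1} is soluble in $\dbZ_2$. By orthogonality and \eqref{4.2},
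$$\frac1{L_1}\sum_{N=1}^{L_1}|\grS_{L_1}(N)-1|^2\ll\sum_{q>z}q^{-2\sigma}\ll z^{1-2\sigma}.$$
Hence, for large $X$, there are $O(Xz^{1-2\sigma})$ integers $N\le X$ with $\grS_{L_1}(N)<\frac12$. Fix $h\ge1$, and discard these integers together with the multiples of $2^h$.

For each remaining $N$, any $2$-adic solution of \eqref{1.1} has a variable not divisible by $2^h$. Lemma \ref{l51} therefore shows that
$$\grS_L(N)\grJ_Q(N/X)\ge c,$$
where $c=c(z,h)>0$ is independent of $Q$. If such an $N$ is not represented, then \eqref{5.1} forces $|E(N)|\ge c/2$ for large $X$. But Bessel's inequality and Lemma \ref{l42} give
$$\sum_N|E(N)|^2\le X^2\int_{[0,1)\setminus\grM(Q)}|\Phi(\alpha)|^2\d\alpha\ll XQ^{-\nu}.$$
For large $X$, the number of exceptions in $(X/2,X]$ is therefore
$$\ll X\bigl(z^{1-2\sigma}+2^{-h}+c(z,h)^{-2}Q^{-\nu}\bigr).$$
Since $\sigma>\frac12$, the factor in parentheses can be made arbitrarily small by choosing first $z$ and $h$, and then $Q$. Summation over dyadic intervals completes the proof.
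\end{proof}

\end{document}
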